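\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CN}{\mathbb{C}^{\mathbb{N}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ps}{\mathcal{P}_{\mathrm{sm}}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Benjamin-Ono flow on probability measures]{The Benjamin-Ono flow on probability measures, and the threshold for Gaussian data}
\author{Claude}
\date{Autonomous unpublished manuscript}

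\begin{abstract}
We show that the periodic Benjamin-Ono equation is globally well-posed on a compact phase space. If a solution is described by the ground state density of its Lax operator and observed in a suitable moving frame, then the flow extends continuously to all probability measures on the circle. This classifies the distributional limits of smooth solutions in such frames. The Birkhoff map becomes a homeomorphism from the measures of infinite support onto the space of all complex sequences. As an application, the renormalized solutions with Gaussian data $\sum |n|^{\alpha}g_ne^{inx}$ converge in this phase space if and only if $\alpha<\frac14$. Thus the probabilistic threshold is $H^{-3/4}$, a quarter of a derivative below scaling.
\end{abstract}

\maketitle

\section{Introduction}
Our subject is the Benjamin-Ono equation on the circle $\T=\R/2\pi\mathbb{Z}$,
\begin{equation}\label{bo}
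\partial_tu=\partial_x(|D|u-u^2),\qquad D=-i\partial_x,
\end{equation}
with $u$ real and of mean zero. (Reversing time and doubling $u$ gives the normalization of \cite{De15}.) The equation is Hamiltonian and completely integrable, and its scaling-critical Sobolev space is $H^{-1/2}$.

Let us recall the deterministic theory. Building on the gauge transform of Tao \cite{Ta04}, Molinet \cite{Mo08} obtained global well-posedness in $L^2$. G\'erard and Kappeler \cite{GK21} then constructed global Birkhoff coordinates. With these, G\'erard, Kappeler and Topalov \cite{GKT23} proved well-posedness in $H^s$ for $s>-\frac12$ and ill-posedness for $s\le-\frac12$. Killip, Laurens and Vi\c{s}an \cite{KLV24} gave another proof of the positive result, which also covers the line, and G\'erard and Topalov \cite{GT23} reached a logarithmic refinement of $H^{-1/2}$. G\'erard \cite{Ge23} found an explicit formula for the solution. It is observed in \cite{GKT23} that a time-dependent translation repairs some of the counterexamples below $H^{-1/2}$, but not all of them.

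On the probabilistic side, Tzvetkov \cite{Tz10} constructed the Gibbs measure, which lives just below $L^2$, and Deng \cite{De15} proved its invariance. The measures attached to the higher conservation laws are treated in \cite{TV14,DTV15}. One motivation given in \cite{De15} is to find the roughest generic data that can still be evolved. Tzvetkov \cite{Tz23} observed that the flow in Birkhoff coordinates can be renormalized for random sequences with amplitudes in $\ell^4$. He asked for an extension of the Birkhoff map to that setting, and predicted probabilistic well-posedness of \eqref{bo} at the level $|n|^{-1/2}\widehat u(n)\in\ell^4$, far below $H^{-1/2}$.

In this paper we remove the regularity restriction from the deterministic theory by changing the unknown. The new unknown is a probability measure on $\T$, and the flow is continuous on the compact set of all such measures. The Birkhoff map then reaches every complex sequence. We use this to prove Tzvetkov's prediction up to a logarithmic factor, and to show that the $\ell^4$ condition is necessary. For power law spectra the two results meet exactly.

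\begin{remark}
The Gaussian threshold is an instance of variance blowup. See \cite{OT26} for a discussion of this phenomenon, and \cite{Fo26} for almost sure global well-posedness of the BBM equation up to its threshold.
\end{remark}

\subsection{Notation and preliminaries}
We normalize $dx$ to have total mass one and write $z=e^{ix}$. Let $L^2_+$ be the Hardy space, $\Pi$ the orthogonal projection onto it, and $C^\infty_+=C^\infty\cap L^2_+$. A \emph{polynomial} is a polynomial in $z$. Multiplication by $z$ is denoted by $S$, and $S^*$ is its adjoint in the Hilbert space under discussion.

Let $\VV$ be the space of smooth real functions with mean zero. Let $\PP$ be the set of Borel probability measures on $\T$ with the weak topology; it is compact and metrizable. We write $\PP_\infty$ for the measures of infinite support, and $\Ps$ for those with a smooth, strictly positive density. The set $\Ps$ is dense in $\PP$. The space $\CN$ of sequences $(\zeta_n)_{n\geq1}$ carries the product topology.

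The Lax operator of $u\in\VV$ is $L_uf=Df-\Pi(uf)$, acting on $L^2_+$. Its lowest eigenvalue is simple and will be denoted by $-\Lambda(u)$. If $f_0$ is a normalized eigenfunction for it, we set
\[
\mu(u)=|f_0|^2dx\in\PP .
\]
The number $\Lambda$ is conserved by \eqref{bo}. To a smooth solution $u$ we associate
\begin{equation}\label{frame}
\widetilde u(t,x)=u(t,x+2\Lambda t),\qquad\text{so that}\qquad
\partial_t\widetilde u=\partial_x(|D|\widetilde u-\widetilde u^2+2\Lambda\widetilde u).
\end{equation}

\subsection{The main results, and the main obstacles}
\begin{theorem}[Global well-posedness on $\PP$]\label{main1}
The map $u\mapsto\mu(u)$ is a bijection from $\VV$ onto $\Ps$. There are unique continuous maps
\[
\R\times\PP\ni(t,\mu)\mapsto\Phi_t\mu\in\PP,\qquad
\PP\ni\mu\mapsto U^\mu\in\mathcal D'(\R\times\T)
\]
such that $\Phi_t\mu(u(0))=\mu(\widetilde u(t))$ and $U^{\mu(u(0))}=\widetilde u$ for every smooth solution $u$ of \eqref{bo}. They have the following properties.

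(1) The maps $\Phi_t$ form a group, and $U^{\Phi_s\mu}(t)=U^\mu(t+s)$.

(2) We have $U^\mu=w_0+\partial_tw_1+\partial_t^2w_2$, where each $w_j$ is a continuous function of $(t,\mu)$ with values in the unit ball of $L^2(\T)$. For \emph{every} sequence of smooth solutions $u_j$, a subsequence of $\widetilde u_j$ converges in $\mathcal D'(\R\times\T)$. The possible limits are exactly the distributions $U^\mu$, $\mu\in\PP$.

(3) If $\mu\in\PP_\infty$ and $\mu_j\in\PP$, then $U^{\mu_j}\to U^\mu$ if and only if $\mu_j\to\mu$.
\end{theorem}

Both maps are explicit; see \eqref{flow} and \eqref{defU}. By part (2), the phase space cannot be enlarged to produce further limits in the frame \eqref{frame}. By \eqref{frame}, the renormalized nonlinearity $\partial_x(\widetilde u_j^2-2\Lambda_j\widetilde u_j)$ converges along with $\widetilde u_j$, and its limit depends only on $\mu$. In this sense $U^\mu$ solves the equation.

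\begin{theorem}[Birkhoff coordinates]\label{main2}
Regarded as a map on $\Ps$, the Birkhoff map of \cite{GK21} extends to a homeomorphism $\zeta:\PP_\infty\to\CN$. The set $\PP_\infty$ is invariant under $\Phi_t$, and
\begin{equation}\label{rot}
\zeta_n(\Phi_t\mu)=e^{it\omega_n}\zeta_n(\mu),\qquad \omega_n=n^2+2\sum_{k<n}(n-k)|\zeta_k(\mu)|^2 .
\end{equation}
In particular every orbit in $\PP_\infty$ is almost periodic. Every product of rotation invariant probability laws on $\mathbb C$, with no condition on their sizes, defines an invariant measure of $\Phi_t$.
\end{theorem}

For comparison, $H^s$ with $s>-\frac12$ corresponds to $\sum n^{1+2s}|\zeta_n|^2<\infty$ by \cite{GKT23}. Approximation by smooth data shows that the solutions constructed there are $U^\mu(t,x-2\Lambda t)$, with $\Lambda=\sum|\zeta_n|^2$.

Now let $a_n\ge0$ be a sequence that does not vanish identically. Let $g_n$ be independent complex Gaussians with $\E|g_n|^2=1$, and let $u_N$ solve \eqref{bo} with
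\begin{equation}\label{data}
u_N(0)=\sum_{n=1}^Na_n(g_nz^n+\overline{g_n}z^{-n}).
\end{equation}
Put $\sigma_n=a_n^2/n$. Given deterministic constants $c_N$, set $v_N(t,x)=u_N(t,x+2c_Nt)$. This is the solution of $\partial_tv=\partial_x(|D|v-v^2+2c_Nv)$ with data \eqref{data}.

\begin{theorem}[The threshold for Gaussian data]\label{main3}
(1) Suppose that $\sum\sigma_n^2\log^2(n+1)<\infty$, and take $c_N=\sum_{n\le N}\sigma_n$. Then, almost surely, $\mu(v_N(t))$ converges in $\PP$ locally uniformly in $t\in\R$, and $v_N$ converges in $\mathcal D'(\R\times\T)$. The limit of $v_N$ is nonzero and has the form $U^\mu(t,x-2\xi t)$, with random $\mu\in\PP_\infty$ and $\xi\in\R$.

(2) Suppose that $\sum\sigma_n^2=\infty$, and let $c_N$ and $T>0$ be arbitrary. Then no subsequence of $\mu(v_N(\cdot))$ converges in probability in $C([0,T];\PP)$. Also, there is no subsequence along which all the Fourier coefficients $\widehat{v_N}(\cdot,k)$ converge in probability in $L^1(0,T)$. In particular $v_N$ does not converge in probability in $C([0,T];H^s)$ for any $s$.
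\end{theorem}

If $a_n=n^\alpha$, then (1) applies for $\alpha<\frac14$ and (2) applies for $\alpha\ge\frac14$. The limiting data lie in $H^s$ exactly for $s<-\frac12-\alpha$. The regularity of \cite{De15} is $\alpha=-\frac12$, and white noise is $\alpha=0$. No invariant measure is used in the proof, and the limit does not depend on the form of the truncation (Remark \ref{moll}).

\begin{remark}
We point out what is not claimed. The function that is continuous in time, and that attains the initial datum, is the measure $\Phi_t\mu$. We control $U^\mu$ only as a distribution in space and time, and we do not prove convergence of $v_N(t)$ at a fixed time. For general sequences $a_n$, a logarithmic gap remains between the two parts of Theorem \ref{main3}.
\end{remark}

The first obstacle is that no norm of $u$ is available. We factor out the ground state of $L_u$, which removes $u$ from the operator altogether. What is left is the harmonically weighted Dirichlet form of $\mu(u)$, introduced by Richter \cite{Ri91} in the study of two-isometries (see also \cite{RS91}). This form makes sense for every measure. The change of unknown is in the spirit of the transformation of Bock and Kruskal \cite{BK79} and of the gauge in \cite{KLV24}.

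The second obstacle is that the formula of \cite{Ge23} involves the vectors $1$ and $\Pi u$, which need not survive the limit. We rewrite it as a trace, extending the determinant formula for finite gap potentials in \cite{GK21}. The trace converges for complex time, with a bound that does not depend on the solution.

Finally, for singular $\mu$ the Dirichlet form need not be closable in $L^2(\mu)$, and the Hilbert space itself varies with $\mu$. We handle both points by Fej\'er means, whose contractivity for these forms is due to Mashreghi and Ransford \cite{MR19}. They approximate the resolvent by finite rank operators, uniformly on $\PP$. After this, Theorem \ref{main3} reduces to a question about ground states at time zero.

\subsection{Plan of the paper}
Sections \ref{s:ground} and \ref{s:trace} concern smooth solutions. In Sections \ref{s:op}--\ref{s:birk} we build the operator, the flow and the Birkhoff coordinates on $\PP$. Section \ref{s:prob} contains the probabilistic estimates, and the three theorems are proved in Section \ref{s:end}.

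\section{The gauge transform I: Factoring out the ground state}\label{s:ground}
We use the following known facts. Smooth data give global smooth solutions.

\begin{proposition}[\cite{GK21}; \cite{Ge23}, Theorem 3 and its proof]\label{known}
Let $u_0\in\VV$.

(1) The operator $L_{u_0}$ is self-adjoint and bounded below, with form domain $H^{1/2}\cap L^2_+$ and compact resolvent. Its eigenfunctions are smooth, and consecutive eigenvalues differ by at least $1$.

(2) Let $u$ be the solution with data $u_0$. There are unitary operators $\mathcal U(t)$ with
\[
\mathcal U^*L_{u(t)}\mathcal U=L_{u_0},\qquad \mathcal U^*S^*\mathcal U=e^{it(L_{u_0}+1)^2}S^*e^{-itL_{u_0}^2}.
\]
Moreover $\widehat u(t,k)=\langle(e^{it(2L_{u_0}+1)}S^*)^k\Pi u_0,1\rangle$ for $k\ge1$.
\end{proposition}

For $\psi\in C^\infty_+$ let $B\psi=(\psi-\widehat\psi(0))/z$, and define
\[
d(\psi)=\sum_{k\ge1}|B^k\psi|^2=\sum_{n,p\geq 0}\min(n,p)\widehat\psi(n)\overline{\widehat\psi(p)}z^{n-p},
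\qquad \DD_\mu(\psi)=\int d(\psi)\,d\mu .
\]
We write $\DD_\rho$ when $\mu=\rho\,dx$. Since $2\min(n,p)=n+p-|n-p|$, we have
\begin{equation}\label{dform}
d(\psi)=\re(\overline\psi D\psi)-\tfrac12|D|(|\psi|^2).
\end{equation}
We also have
\begin{equation}\label{twoiso}
\DD_\mu(z\psi)=\DD_\mu(\psi)+\int|\psi|^2d\mu .
\end{equation}
Let $u\in\VV$ and $f,\psi\in C^\infty_+$, and put $\rho=|f|^2$. Taking the real part of $\int\overline{f\psi}(D-u)(f\psi)\,dx$ and using \eqref{dform}, we obtain
\begin{equation}\label{gst}
\begin{gathered}
\langle L_u(f\psi),f\psi\rangle=\DD_\rho(\psi)+\int W(u,f)|\psi|^2dx,\\
W(u,f):=\tfrac12|D|\rho+\re(\overline fDf)-u\rho .
\end{gathered}
\end{equation}

\begin{proposition}\label{ground}
Let $u\in\VV$. Its ground state $f_0$ has no zero in the closed unit disc, and
\begin{equation}\label{gst2}
\langle(L_u+\Lambda(u))(f_0\psi),f_0\psi\rangle=\DD_{\mu(u)}(\psi),\qquad\psi\in C^\infty_+ .
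\end{equation}
The map $u\mapsto\mu(u)$ is a bijection from $\VV$ onto $\Ps$.
\end{proposition}

\begin{proof}
Let $\rho=|f_0|^2$. The function $(D-u+\Lambda)f_0$ has only strictly negative frequencies. Hence so does $e=\overline{f_0}(D-u+\Lambda)f_0$. Since $e-\overline e=D\rho$, we get $e=(1-\Pi)D\rho$, and therefore $\re e=-\frac12|D|\rho$. This says that $W(u,f_0)=-\Lambda\rho$, which gives \eqref{gst2}.

If $f_0(x)=0$ for some $x\in\T$, then $e(x)=0$ and so $|D|\rho(x)=0$. This is impossible, because at a zero of $\rho$
\[
|D|\rho(x)=-\int\frac{\rho(y)}{2\sin^2((x-y)/2)}\,dy<0 .
\]
If $f_0$ vanishes in the open disc, write $f_0=bF$ with $b$ a Blaschke factor and $F\in C^\infty_+$. Then $\|F\|=1$. As $Db/b$ is a Poisson kernel,
\[
\langle L_uF,F\rangle=\langle L_uf_0,f_0\rangle-\int\frac{Db}{b}|F|^2dx<-\Lambda,
\]
which is again impossible.

It follows that $\rho$ determines $f_0$ up to a phase. The identity $W(u,f_0)=-\Lambda\rho$ then determines $u-\Lambda$, hence $u$. Conversely, given $\rho\,dx\in\Ps$, put $f=\exp(\Pi\log\rho-\frac12\int\log\rho\,dx)$, so that $|f|^2=\rho$. Choose $u\in\VV$ so that $W(u,f)$ is a constant multiple of $\rho$. Every element of $C^\infty_+$ has the form $f\psi$. Since $\DD_\rho\geq0$ and $\DD_\rho(1)=0$, \eqref{gst} shows that $f$ is the ground state of $u$.
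\end{proof}

For $u,\varphi\in\VV$ and $\mu=\mu(u)$, the variational principle and \eqref{gst2} give
\begin{equation}\label{var}
\frac{\int\varphi|\psi|^2d\mu-\DD_\mu(\psi)}{\int|\psi|^2d\mu}\le\Lambda(u+\varphi)-\Lambda(u)\le\int\varphi\,d\mu(u+\varphi)
\end{equation}
for every nonzero polynomial $\psi$. The second inequality is the first one with $\psi=1$ and with the roles of $u$ and $u+\varphi$ exchanged.

\section{The gauge transform II: A trace formula}\label{s:trace}
\begin{proposition}\label{trace}
Let $u$ be a smooth solution with data $u_0$, and let $f_0$ be the ground state of $u_0$. Put $L=L_{u_0}+\Lambda$ and $V(t)=e^{it(2L+1)}S^*$. Let $k\ge1$.

(1) For real $t$ we have $\int z^k\,d\mu(\widetilde u(t))=\langle(Se^{-it(2L+1)})^kf_0,f_0\rangle$.

(2) The function $\tr V(t)^k$, defined for $\im t>0$, extends continuously to $\im t\geq0$. On the real axis it equals the $k$-th Fourier coefficient of $\widetilde u(t)$.
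\end{proposition}

\begin{proof}
The ground state of $u(t)$ is $\mathcal U(t)f_0$. By Proposition \ref{known},
\[
\mathcal U^*S\,\mathcal U=e^{itL_{u_0}^2}\big(Se^{-it(2L_{u_0}+1)}\big)e^{-itL_{u_0}^2}.
\]
Since $f_0$ is an eigenvector of $L_{u_0}$, this gives (1); the translation in \eqref{frame} replaces $L_{u_0}$ by $L$.

In the same way, the $k$-th Fourier coefficient of $\widetilde u(t)$ is $\langle V(t)^k\Pi u_0,1\rangle$. As $L\ge0$, this expression is continuous for $\im t\ge0$. Now let $\im t>0$. The eigenvalues of $L$ are separated by at least $1$, so $V$ is of trace class. We have $S^*D=(D+1)S^*$ and $S^*\Pi(u_0f)=\Pi(u_0S^*f)+\langle f,1\rangle S^*\Pi u_0$. Consequently
\[
VL-LV=V-\langle\cdot,1\rangle V\Pi u_0
\]
on the domain of $L$, and therefore
\[
V^kL-LV^k=kV^k-\sum_{j=0}^{k-1}\langle V^{k-1-j}\,\cdot\,,1\rangle V^{j+1}\Pi u_0 .
\]
The left hand side has zero diagonal in an eigenbasis of $L$. Summing the diagonal of the right hand side yields $k\tr V^k=k\langle V^k\Pi u_0,1\rangle$.
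\end{proof}

\section{The compact phase space I: The operator attached to a measure}\label{s:op}
\subsection{Fej\'er means}
For $K\geq 1$ and a polynomial $\psi$, let $F_K\psi=\sum_{0\le n<K}(1-n/K)\widehat\psi(n)z^n$. The second inequality below comes from \cite{MR19}; we include the short proof.

\begin{lemma}\label{fejer}
At every point of $\T$ we have $|\psi-F_K\psi|^2\le d(\psi)/K$ and $d(F_K\psi)\le d(\psi)$.
\end{lemma}

\begin{proof}
By rotation it is enough to consider $z=1$. Let $b_k=\sum_{n\ge k}\widehat\psi(n)$, so that $d(\psi)=\sum_{k\ge1}|b_k|^2$. We have $\psi-F_K\psi=K^{-1}\sum_{k=1}^Kb_k$, and Cauchy-Schwarz gives the first inequality. Next, $B^kF_K\psi=0$ for $k\geq K$, while
\[
B^kF_K\psi=\Big(1-\frac kK\Big)b_k-\frac1K\sum_{l=k+1}^Kb_l,\qquad1\le k<K .
\]
Each row of this matrix sums to zero, and each earlier row is constant on its support. So the rows are orthogonal. Their squared lengths are $(K-k)(K-k+1)/K^2\le1$, and the matrix is a contraction.
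\end{proof}

\subsection{The definition of $L_\mu$}
Let $\mu\in\PP$, and let $H_\mu$ be the closure of the polynomials in $L^2(\mu)$. The operator $S$ is an isometry of $H_\mu$. The dimension of $H_\mu$ is finite exactly when $\mu$ has finite support. The form
\[
Q_\mu(\psi)=\|\psi\|_\mu^2+\DD_\mu(\psi)=\sum_{k\geq0}\|B^k\psi\|^2_\mu
\]
is positive definite on polynomials, as one sees from the leading coefficient. Let $\mathcal Q_\mu$ be the completion, and $J:\mathcal Q_\mu\to H_\mu$ the natural contraction. It has dense range, but need not be injective. The operator $R_\mu=JJ^*$ is injective, satisfies $0\le R_\mu\le1$, and
\begin{equation}\label{res}
\langle R_\mu h,h\rangle_\mu=\sup_{\psi\text{ polynomial}}\big(2\re\langle h,\psi\rangle_\mu-Q_\mu(\psi)\big).
\end{equation}

\begin{definition}
We set $L_\mu=R_\mu^{-1}-1$. This is a nonnegative self-adjoint operator on $H_\mu$.
\end{definition}

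By the polar decomposition of $J^*$, the form domain of $L_\mu$ is the range of $J$, and
\begin{equation}\label{relax}
\|(1+L_\mu)^{1/2}h\|_\mu^2=\min\{Q_\mu(\psi):\psi\in\mathcal Q_\mu,\ J\psi=h\}.
\end{equation}
In particular $L_\mu1=0$. By \eqref{twoiso}, $S$ extends to $\mathcal Q_\mu$ and commutes with $J$. Thus for $h$ in the form domain,
\begin{equation}\label{shift}
\|L_\mu^{1/2}Sh\|_\mu^2\le\|L_\mu^{1/2}h\|_\mu^2+\|h\|_\mu^2 .
\end{equation}

Suppose that $\mu=\mu(u)$. By Proposition \ref{ground}, multiplication by $f_0$ is a unitary map $H_\mu\to L^2_+$ that commutes with $S$, and the image of the polynomials is dense in $H^{1/2}\cap L^2_+$. By \eqref{gst2} and \eqref{res}, this map identifies
\begin{equation}\label{ident}
(H_\mu,\,S,\,L_\mu,\,1)\qquad\text{with}\qquad(L^2_+,\,S,\,L_u+\Lambda(u),\,f_0).
\end{equation}

\subsection{Dependence on the measure}
Let $R^K_\mu$ be defined by \eqref{res} with the supremum restricted to $\deg\psi<K$. Then
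\begin{equation}\label{galerkin}
R_\mu^Kh=\sum_{0\le n,p<K}c_{np}(\mu)\langle h,z^p\rangle_\mu z^n .
\end{equation}
The coefficients $c_{np}$ come from inverting the Gram matrix of $Q_\mu$, so they are continuous on $\PP$.

\begin{lemma}\label{unif}
For all $\mu\in\PP$ we have $0\le R_\mu-R^K_\mu\le12K^{-1/2}$.
\end{lemma}

\begin{proof}
The lower bound is clear. If $\|h\|_\mu=1$, only those $\psi$ with $Q_\mu(\psi)\le4$ matter in \eqref{res}. For these, Lemma \ref{fejer} gives $\|\psi-F_K\psi\|_\mu\le2K^{-1/2}$ and
\[
Q_\mu(F_K\psi)\le(1+2K^{-1/2})Q_\mu(\psi)\le Q_\mu(\psi)+8K^{-1/2}.
\]
So replacing $\psi$ by $F_K\psi$ costs at most $12K^{-1/2}$.
\end{proof}

Hence $R_\mu$ is compact. Let $0=\lambda_0(\mu)\le\lambda_1(\mu)\le\cdots$ be the eigenvalues of $L_\mu$, with $\lambda_n=\infty$ if $n\ge\dim H_\mu$.

Let $\mu$ depend continuously on a parameter $y$ in a compact metric space. We call a field of vectors $h_y\in H_{\mu(y)}$ \emph{continuous} if it is a limit, uniformly in $y$, of fields $\sum_{n<K}c_n(y)z^n$ with continuous coefficients. We call a field of operators \emph{continuous} if it is a uniform limit, in operator norm, of finite sums of fields $\langle\cdot,h_y\rangle h'_y$ with $h,h'$ continuous. The moments of $\mu$ are continuous, so inner products of continuous vector fields are continuous functions. It follows that the continuous operator fields form an algebra, which acts on the continuous vector fields. Both classes are stable under left multiplication by $S$.

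\begin{proposition}\label{cont}
(1) Each $\lambda_n:\PP\to[0,\infty]$ is continuous, and $\lambda_{n+1}\ge\lambda_n+1$. In particular $\lambda_n\ge n$.

(2) Let $F(y,\lambda)$ be bounded and continuous for $\lambda\geq0$. Then $F(y,L_\mu)$ preserves the continuous vector fields. If $F\to0$ uniformly as $\lambda\to\infty$, then $F(y,L_\mu)$ is a continuous operator field.

(3) If $A$ and $E$ are continuous operator fields and the trace norm of $E$ is bounded, then $\tr(AE)$ is continuous.
\end{proposition}

\begin{proof}
(1) The nonzero eigenvalues of $R_\mu^K$ are the nonzero min-max values of $\|\psi\|_\mu^2/Q_\mu(\psi)$ on the polynomials of degree less than $K$. These values are continuous in $\mu$. By Lemma \ref{unif}, so is $(1+\lambda_n)^{-1}$. The inequality holds on $\Ps$ by \eqref{ident} and Proposition \ref{known}, hence everywhere.

(2) By \eqref{galerkin} and Lemma \ref{unif}, $R_\mu$ is a continuous operator field. If $F$ vanishes at infinity, it is a uniform limit of polynomials in $(1+\lambda)^{-1}$ without constant term, with coefficients continuous in $y$. This proves the second claim. For the first claim it is enough to consider a polynomial field $\psi$. By \eqref{relax}, $\|\mathbf 1_{L_\mu>M}\psi\|_\mu^2\le Q_\mu(\psi)/M$. So we may cut $F$ off at $\lambda\sim M$ with a uniformly small error, and apply the second claim.

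(3) Approximating $A$ in norm, we may assume that $A=\langle\cdot,h\rangle h'$. Then $\tr(AE)=\langle Eh',h\rangle$.
\end{proof}

\section{The compact phase space II: The flow and the solution}\label{s:flow}
\begin{proposition}\label{pflow}
For $t\in\R$ and $\mu\in\PP$ there is a unique $\Phi_t\mu\in\PP$ such that
\begin{equation}\label{flow}
\int z^k\,d\Phi_t\mu=\big\langle(Se^{-it(2L_\mu+1)})^k1,1\big\rangle_\mu,\qquad k\ge0 .
\end{equation}
It is jointly continuous in $(t,\mu)$. For smooth solutions, $\Phi_t\mu(u(0))=\mu(\widetilde u(t))$.
\end{proposition}

\begin{proof}
The right hand side of \eqref{flow} is continuous in $(t,\mu)$, by Proposition \ref{cont}(2). For $\mu\in\Ps$ it is the moment sequence of $\mu(\widetilde u(t))$, by Proposition \ref{trace}(1) and \eqref{ident}. Since $\Ps$ is dense and $\PP$ is compact, it is the moment sequence of a probability measure for every $\mu$. Continuity of all the moments is continuity in $\PP$.
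\end{proof}

For $\im t>0$ and $k\ge1$ define
\[
V_\mu(t)=e^{it(2L_\mu+1)}S^*,\qquad A_k(t,\mu)=\tr V_\mu(t)^k .
\]
The function $A_k$ is holomorphic in $t$. Let $\varepsilon=\im t$. H\"older's inequality for Schatten norms and the bound $\lambda_n\ge n$ give the basic estimate
\begin{equation}\label{universal}
|A_k(t,\mu)|\le\sum_{n\ge0}e^{-k\varepsilon(2n+1)}=\frac1{2\sinh k\varepsilon}\le\frac1{2k\varepsilon}.
\end{equation}

\begin{proposition}\label{pU}
The boundary values $A_k(t+i0,\mu)$ exist in $\mathcal D'(\R)$, and
\begin{equation}\label{defU}
U^\mu=2\re\sum_{k\ge1}A_k(t+i0,\mu)z^k
\end{equation}
has the decomposition stated in Theorem \ref{main1}(2). In particular $U^\mu$ is continuous in $\mu$. For smooth solutions, $U^{\mu(u(0))}=\widetilde u$.
\end{proposition}

\begin{proof}
Let $E=e^{-i\bar t(2L_\mu+1)/2}$. Locally in $\{\im t>0\}\times\PP$, this is a continuous operator field with bounded trace norm. We have
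\[
\overline{A_k}=\tr\big[(SE^2)^{k-1}SE\cdot E\big],
\]
so $A_k$ is jointly continuous by Proposition \ref{cont}(3).

If $a$ is holomorphic near the closed upper half plane, Taylor's formula gives
\[
a(t)=a(t+i)-i\partial_ta(t+i)-\partial_t^2\int_0^1\varepsilon\,a(t+i\varepsilon)\,d\varepsilon .
\]
Apply this to $A_k(\cdot+i\delta,\mu)$ and let $\delta\downarrow0$. By \eqref{universal} and dominated convergence, the boundary value exists and is given by the same formula. Thus $U^\mu=w_0+\partial_tw_1+\partial_t^2w_2$, where the $k$-th Fourier coefficients of the real functions $w_0,w_1,w_2$ are
\[
A_k(t+i,\mu),\qquad-iA_k(t+i,\mu),\qquad-\int_0^1\varepsilon A_k(t+i\varepsilon,\mu)\,d\varepsilon .
\]
Each is continuous in $(t,\mu)$ and bounded by $1/(2k)$. Hence $w_j$ is continuous with values in $L^2(\T)$, and $\|w_j\|_{L^2}^2\le\pi^2/12<1$. The last assertion is Proposition \ref{trace}(2).
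\end{proof}

\begin{remark}\label{atoms}
If $\mu$ has exactly $K$ points in its support, then $V_\mu(t)$ is a unitary $K\times K$ matrix for real $t$. Denote its eigenvalues by $e^{-ix_j(t)}$. Then $U^\mu=\sum_j\delta_{x_j(t)}-K$, which describes $K$ solitons of zero width.
\end{remark}

\section{The compact phase space III: Birkhoff coordinates}\label{s:birk}
\subsection{Review of the smooth case}
We recall what we need from \cite{GK21}. Let $u\in\VV$, and let $\lambda_n=\lambda_n(\mu(u))$ be the eigenvalues of $L_u+\Lambda$. The \emph{gaps} are $\gamma_n=\lambda_n-\lambda_{n-1}-1\geq0$, so that $\lambda_n=n+\gamma_1+\dots+\gamma_n$. One has $\Lambda=\sum\gamma_n$. The orthonormal eigenfunctions are fixed by the conditions $\langle1,f_0\rangle>0$ and $\langle f_n,Sf_{n-1}\rangle>0$. For $q,n\ge1$ put
\[
G_q(\lambda)=1-\frac{\gamma_q}{\lambda_q-\lambda},\qquad
\kappa_0=\prod_{q}G_q(0),\qquad
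\kappa_n=\frac1{\lambda_n}\prod_{q\ne n}G_q(\lambda_n),
\]
\[
\nu_n=\Big(1-\frac{\gamma_n}{\lambda_n}\Big)\prod_{q\ne n}\frac{G_q(\lambda_n)}{G_q(\lambda_{n-1}+1)} .
\]
The Birkhoff coordinates are $\zeta_n=\langle1,f_n\rangle/\sqrt{\kappa_n}$. They satisfy $\zeta_0=1$ and $|\zeta_n|^2=\gamma_n$ for $n\geq1$. The matrix $M_{np}=\langle f_p,Sf_n\rangle$ of $S^*$, where $n,p\geq0$, is given by
\begin{equation}\label{M}
M_{n,n+1}=\sqrt{\nu_{n+1}},\qquad
M_{np}=\sqrt{\frac{\nu_{n+1}\kappa_p}{\kappa_{n+1}}}\,\frac{\zeta_{n+1}\overline{\zeta_p}}{\lambda_p-\lambda_n-1}\quad(p\ne n+1).
\end{equation}
Every finitely supported sequence is the image of some $u\in\VV$. Under \eqref{bo}, $\zeta_n$ rotates with frequency $n^2-2\sum_k\min(n,k)\gamma_k$. Finally, the normalization gives $\zeta_n(u(\cdot+y))=e^{iny}\zeta_n(u)$.

\subsection{The extension}
The products $\kappa_n$ may diverge to zero for general gaps, but only their ratios appear in \eqref{M}.

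\begin{lemma}\label{prod}
The quantities $\nu_n$ and $\kappa_p/\kappa_n$ extend to continuous positive functions of $\gamma\in[0,\infty)^{\mathbb N}$, for the product topology.
\end{lemma}

\begin{proof}
We have $G_q(\lambda)=(\lambda_{q-1}+1-\lambda)/(\lambda_q-\lambda)$. Since $\lambda_{j+1}\geq\lambda_j+1$, every factor that occurs is positive and depends continuously on finitely many gaps. Apart from finitely many factors, both quantities are products of ratios $G_q(\lambda)/G_q(\lambda')$, where $\lambda$ and $\lambda'$ are locally bounded functions of $\gamma$. For $\lambda<K$,
\[
\sum_{q>K}|\partial_\lambda\log G_q(\lambda)|\le\sum_{q>K}\Big(\frac1{\lambda_{q-1}-\lambda}-\frac1{\lambda_q-\lambda}\Big)\le\frac1{K-\lambda}.
\]
So the sums of the logarithms of these ratios converge locally uniformly.
\end{proof}

\begin{proposition}\label{homeo}
The map $\zeta$ extends from $\Ps$ to a homeomorphism $\PP_\infty\to\CN$. For $\mu\in\PP_\infty$ we have $|\zeta_n|^2=\gamma_n$, and the matrix of $S^*$ in a suitable orthonormal eigenbasis of $L_\mu$ is \eqref{M}.
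\end{proposition}

\begin{proof}
A measure belongs to $\PP_\infty$ exactly when all its $\lambda_n$ are finite. By Proposition \ref{cont}(1), the gaps are continuous on $\PP_\infty$. Let $\chi$ be continuous and supported in $(-1,1)$, with $\chi(0)=1$. Then $P_n=\chi(L_\mu-\lambda_n(\mu))$ is the $n$-th spectral projection. Define
\[
f_0=1,\qquad f_n=\nu_n^{-1/2}P_nSf_{n-1}.
\]
By Proposition \ref{cont}(2) and Lemma \ref{prod}, these are continuous vector fields over any compact subset of $\PP_\infty$, and in particular along convergent sequences. On $\Ps$ they correspond under \eqref{ident} to the eigenfunctions above. By density they have norm one everywhere, so they form an orthonormal eigenbasis of $H_\mu$.

The entries $M_{np}=\langle f_p,Sf_n\rangle_\mu$ are therefore continuous on $\PP_\infty$. Solving the case $p=0$ of \eqref{M} for $\zeta_{n+1}$ extends $\zeta$ continuously. All of \eqref{M}, and the identity $|\zeta_n|^2=\gamma_n$, persist by density. Thus $\zeta(\mu)$ determines the matrix of $S$, and with it the moments $\langle S^kf_0,f_0\rangle_\mu$. So $\zeta$ is injective.

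Now suppose that $\mu_j\in\PP_\infty$ and $\zeta(\mu_j)\to\zeta^*$ in $\CN$. Any limit point $\mu\in\PP$ of this sequence satisfies $\lambda_n(\mu)=n+\sum_{k\le n}|\zeta_k^*|^2<\infty$. Hence $\mu\in\PP_\infty$ and $\zeta(\mu)=\zeta^*$. By compactness and injectivity, $\mu_j\to\mu$. This proves continuity of the inverse. Applied to the truncations of an arbitrary $\zeta^*$, it also proves surjectivity.
\end{proof}

\subsection{The solution determines the measure}
\begin{proposition}\label{inj}
If $\mu\in\PP_\infty$, $\mu'\in\PP$ and $U^\mu=U^{\mu'}$, then $\mu=\mu'$.
\end{proposition}

\begin{proof}
A holomorphic function is determined by its boundary values, so $U^\mu$ determines all the $A_k$. By Newton's identities it determines the traces $\tau_k(t)$ of the exterior powers of $V_\mu(t)$. In the eigenbasis,
\[
\tau_k(t)=\sum_{\#I=k}\det(M_{np})_{n,p\in I}\,\exp\Big(it\sum_{n\in I}(2\lambda_n+1)\Big),\qquad\im t>0 .
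\]
The series converges absolutely and its frequencies tend to infinity. The smallest frequency is $\sum_{n<k}(2\lambda_n+1)$, which is the $\omega_k$ of \eqref{rot}. It comes only from $I=\{0,\dots,k-1\}$. Call the corresponding minor $\Delta_k$.

We claim that $\Delta_k\ne0$ when $\gamma_k>0$. If $\Delta_k=0$, there is a unit vector $h$ in the span of $f_0,\dots,f_{k-1}$ such that $Sh$ is orthogonal to this span. Then \eqref{shift} gives $\lambda_k\le\lambda_{k-1}+1$, which proves the claim.

There are three kinds of measures.
\begin{itemize}
\item If the support is finite, then $\tau_k=0$ for large $k$, and $U^\mu$ is not smooth by Remark \ref{atoms}.
\item If the support is infinite and $\gamma_n=0$ for $n>K$, then $\mu\in\Ps$ by Proposition \ref{homeo}, so $U^\mu$ is smooth. By \eqref{M}, any row $n\ge K$ of $M$ vanishes except at $p=n+1$. Hence $\tau_k=0$ for $k>K$.
\item If the support is infinite and infinitely many gaps are positive, then $\tau_k\not\equiv0$ for infinitely many $k$, by the claim.
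\end{itemize}
So $\mu$ and $\mu'$ are of the same kind. In the second case we conclude by evaluating $U^\mu$ at $t=0$.

In the third case, let $\ell_k$ be the smallest frequency actually present in $\tau_k$, with $\ell_k=\infty$ if $\tau_k\equiv0$, and put $\ell_0=\omega_0=0$. Then $\ell_k\ge\omega_k$, with equality when $\gamma_k>0$. The sequence $\omega_k-k^2$ has second differences $2\gamma_k$. It is therefore the greatest convex minorant of $\ell_k-k^2$. It follows that $\mu$ and $\mu'$ have the same gaps.

Write $\zeta_n(\mu')=e^{i\theta_n}\zeta_n(\mu)$, with $\theta_0=0$. By \eqref{M} we have $M'_{np}=e^{i(\theta_{n+1}-\theta_p)}M_{np}$, so $\Delta_k'=e^{i\theta_k}\Delta_k$. But $\Delta'_k=\Delta_k$, since both are the coefficient of $e^{it\omega_k}$ in $\tau_k$. Thus $e^{i\theta_k}=1$ whenever $\gamma_k>0$. Hence $\zeta(\mu')=\zeta(\mu)$, and $\mu'=\mu$.
\end{proof}

\section{Probabilistic estimates}\label{s:prob}
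Time plays no role in this section, and $u_N$ denotes the datum \eqref{data}.

\subsection{A criterion for the convergence of ground states}
We use the space $X$ of \cite{GT23}, with norm
\[
\|W\|_X^2=\sum_{j\in\mathbb Z}\varpi_j|\widehat W(j)|^2,\qquad\varpi_j=\frac{\log(|j|+2)}{|j|+1}.
\]
For $\psi\in C^\infty_+$ one has
\begin{equation}\label{formbd}
\Big|\int W|\psi|^2dx\Big|\lesssim\|W\|_X\|\psi\|^2_{H^{1/2}} .
\end{equation}
Indeed, for $j\ge0$, Cauchy-Schwarz bounds the squared modulus of the $j$-th Fourier coefficient of $|\psi|^2$ by a constant times $\|\psi\|_{H^{1/2}}^2\sum_{l\ge j}|\widehat\psi(l)|^2/(l-j+1)$. It remains to note that $\sum_{j=0}^l\varpi_j^{-1}/(l-j+1)\lesssim l+1$.

\begin{lemma}\label{crit}
Let $u_N\in\VV$ and $c_N\in\R$. Let $\phi_N\in C_+^\infty$ have no zero in the closed disc. Assume that $r_N=|\phi_N|^2$ converges uniformly to a strictly positive function, and that $W_N=W(u_N,\phi_N)+c_Nr_N$ converges in $X$. Then $\Lambda(u_N)-c_N$ converges, and the density of $\mu(u_N)$ converges in $L^1(\T)$.
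\end{lemma}

\begin{proof}
By \eqref{gst},
\[
q_N(\psi):=\langle(L_{u_N}+c_N)(\phi_N\psi),\phi_N\psi\rangle=\DD_{r_N}(\psi)+\int W_N|\psi|^2dx .
\]
Recall that $d(\psi)\ge0$ and $\int d(\psi)\,dx=\sum n|\widehat\psi(n)|^2$. The sequence $W_N$ is precompact in $X$, so it is the sum of a uniformly bounded part and an arbitrarily small part in $X$. By \eqref{formbd}, there are $\delta,C>0$ such that
\[
q_N(\psi)\ge\delta\|\psi\|_{H^{1/2}}^2-C\|\psi\|_{L^2}^2,\qquad|q_N(\psi)-q_{N'}(\psi)|\le o(1)\|\psi\|^2_{H^{1/2}}
\]
as $N,N'\to\infty$.

The minimum of $q_N$ subject to $\int r_N|\psi|^2dx=1$ is $e_N=c_N-\Lambda(u_N)$. It is attained at some $\psi_N$, and $\phi_N\psi_N$ is the ground state. The first inequality and a constant test function show that $e_N$ is bounded, and then that $\psi_N$ is bounded in $H^{1/2}$. Testing $q_N$ on $\psi_{N'}$ gives $e_N\le e_{N'}+o(1)$, so $e_N$ converges.

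The vector $\phi_N\psi_{N'}$ has norm $1+o(1)$ and energy $e_N+o(1)$. The next eigenvalue of $L_{u_N}+c_N$ is at least $e_N+1$. So this vector lies within $o(1)$, in $L^2$, of a unimodular multiple of $\phi_N\psi_N$. It follows that $r_N|\psi_N|^2$ is a Cauchy sequence in $L^1$.
\end{proof}

\subsection{Below the threshold}
The exponential ansatz below is the first order approximation to the ground state. It is a close relative of Tao's gauge \cite{Ta04}, and of the transformation used by Hairer and Labb\'e \cite{HL15} for the Anderson model.

\begin{proposition}\label{below}
Suppose that $\sum\sigma_n^2\log^2(n+1)<\infty$, and let $c_N=\sum_{n\le N}\sigma_n$. Almost surely, $\Lambda(u_N)-c_N$ converges and the density of $\mu(u_N)$ converges in $L^1(\T)$.
\end{proposition}

\begin{proof}
Put
\[
m_N=\sum_{n\le N}\frac{a_ng_n}nz^n,\qquad h_N=m_N+\overline{m_N},\qquad\phi_N=e^{m_N},\qquad r_N=e^{h_N}.
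\]
We verify the hypotheses of Lemma \ref{crit}. By Bernstein's inequality from $L^8$ to $L^\infty$, the part of $h_N$ with frequencies of size $K$ has expected supremum
\[
\lesssim K^{1/8}\Big(\sum_{n\sim K}\frac{\sigma_n}n\Big)^{1/2}\lesssim K^{-1/8}.
\]
The same bound holds for differences. So the martingale $h_N$ converges in $L^1(\Omega;C(\T))$, and hence almost surely in $C(\T)$. This settles the hypothesis on $r_N$.

Dropping the index $N$, we have $u=Dm+\overline{Dm}$, $\re(\overline\phi D\phi)=\frac12ur$ and $Dr=r(Dm-\overline{Dm})$. Since $\Pi|D|=\Pi D$, we get
\[
\Pi W_N=-\Pi Y_N,\qquad Y_N:=e^{h_N}\big(\overline{Dm_N}-c_N\big).
\]
As $W_N$ is real, it suffices to prove that $\Pi Y_N$ converges in $X$.

Let $\Gamma(x)=\E\,m_N(x)\overline{m_N(0)}=\sum_{n\le N}\sigma_nz^n/n$ and $s_N=\Gamma(0)$. The sequence $s_N$ converges. We have $\E e^{h_N}=e^{s_N}$ and $\E\big[h_N(x)\overline{Dm_N}(x)\big]=c_N$, so $\E Y_N=0$. The same identities hold for the independent increments. Hence $e^{-s_N}Y_N$ is a martingale.

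To compute its covariance, tilt the Gaussian measure by $e^{h_N(x)+h_N(0)}$, whose expectation is $e^{2s_N+\Gamma(x)+\overline{\Gamma(x)}}$. Under the tilted measure, both $\overline{Dm_N}(x)-c_N$ and $Dm_N(0)-c_N$ have mean $\overline{D\Gamma(x)}$. The expectation of the product of their fluctuations is $\overline{D^2\Gamma(x)}$. Therefore
\[
\E\,Y_N(x)\overline{Y_N(0)}=e^{2s_N}e^{\Gamma+\overline\Gamma}\,\overline{\big(D^2\Gamma+(D\Gamma)^2\big)}=e^{2s_N}e^{\Gamma}\,\overline{D^2e^{\Gamma}} .
\]
Write $e^\Gamma=\sum_{k\ge0}b_kz^k$, where $b_k\ge0$, and put $y_k=kb_k$. Since $Y_N$ is stationary, for $j\ge0$ we obtain
\[
\E|\widehat{Y_N}(j)|^2=e^{2s_N}\sum_{k\ge1}k^2b_kb_{k+j}\le e^{2s_N}\sum_{k\ge1}\frac{k}{k+j}\,(y_k^2+y_{k+j}^2).
\]
Let $\ell(k)=\log(e+k)$. Both $\sum_{j\ge0}\varpi_jk/(k+j)$ and $\sum_{0\le j<k}\varpi_j$ are $O(\ell(k)^2)$. Thus
\[
\E\|\Pi Y_N\|_X^2\lesssim\sum_k\ell(k)^2y_k^2 .
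\]
The identity $De^\Gamma=e^\Gamma D\Gamma$ gives $y_k\le(\sigma*b)_k$. The function $\ell$ is subadditive and at least $1$. Expanding the exponential, we find
\[
\sum_k\ell(k)b_k\le e^{s_N}\Big(1+\sum_n\frac{\ell(n)\sigma_n}{n}\Big),
\]
which is bounded in $N$ by Cauchy-Schwarz. Young's inequality now gives $\|\ell y\|_{\ell^2}\le2\|\ell\sigma\|_{\ell^2}\|\ell b\|_{\ell^1}\lesssim1$. So $e^{-s_N}\Pi Y_N$ is a martingale bounded in $L^2(\Omega;X)$, and it converges almost surely and in $L^2(\Omega;X)$.
\end{proof}

\begin{remark}\label{moll}
Replace the sharp cutoff in \eqref{data} by finitely supported multipliers $\theta_N(n)\in[0,1]$ that tend to $1$ for each $n$, and take $c_N=\sum\theta_N(n)^2\sigma_n$. Let $g'$ be an independent copy of $g$. The new $h_N$ and $e^{-s_N}\Pi Y_N$ are obtained from the two martingale limits by the operator
\[
F(g)\longmapsto\E'F\big(\theta_Ng+(1-\theta_N^2)^{1/2}g'\big).
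\]
These operators are contractions of $L^1(\Omega;C(\T))$ and of $L^2(\Omega;X)$, and they tend strongly to the identity. Apply Lemma \ref{crit} along almost surely convergent subsequences, interlaced with the original sequence. This shows that Proposition \ref{below}, and hence Theorem \ref{main3}(1), hold with convergence in probability and with the same limits.
\end{remark}

\subsection{At and above the threshold}
The next proof uses the method of Chatterjee \cite{Ch19} for lower bounds on fluctuations: we perturb the data in a way that their law does not detect.

\begin{proposition}\label{above}
Suppose that $\sum\sigma_n^2=\infty$. For any constants $c_N$, no subsequence of $\Lambda(u_N)-c_N$ is tight.
\end{proposition}

\begin{proof}
Fix $K>0$. Let $\Sigma_N=\sum_{n\le N}\sigma_n^2$ and $\beta_n=K\sigma_n/\Sigma_N$ for $n\le N$. With an independent copy $g'$ of $g$, put
\[
m=\sum_{n\le N}\frac{a_n\sqrt{\beta_n}\,g_n'}nz^n,\qquad\varphi=Dm+\overline{Dm}.
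\]
Adding $\varphi$ to $u_N$ multiplies the variance of the $n$-th mode by $1+\beta_n$. The relative entropy of the new law with respect to the old one is
\[
\sum_n\big(\beta_n-\log(1+\beta_n)\big)\le\frac{K^2}{2\Sigma_N}\longrightarrow0 .
\]
By Pinsker's inequality, the total variation distance between these laws tends to zero.

Condition on $u_N$, and let $\mu=\mu(u_N)$. By \eqref{var},
\[
\Lambda(u_N+\varphi)-\Lambda(u_N)\ge\frac{Z}{\|1+m\|_\mu^2},\qquad Z=\int\varphi|1+m|^2d\mu-\DD_\mu(m).
\]
We have $\DD_\mu(z^n)=n$ for every probability measure, so $\E'\DD_\mu(m)=\sum\sigma_n\beta_n=K$. The terms of odd degree in $g'$ have mean zero, and $\E'[\varphi(m+\overline m)]=2K$ at every point. Hence $\E'Z=K$.

The variable $Z_0=Z-K$ is a centered polynomial of degree at most three in Gaussians. Hypercontractivity gives $\|Z_0\|_4\le3^{3/2}\|Z_0\|_2$, and so $\|Z_0\|_2\le27\|Z_0\|_1$. Also $\|Z_0\|_1=2\E'\max(Z_0,0)\le2\|Z_0\|_2\,\Prob'(Z_0\ge0)^{1/2}$. Thus $\Prob'(Z\ge K)\ge p_0:=54^{-2}$. Moreover,
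\[
\E'\|m\|_\mu^2=\frac K{\Sigma_N}\sum_{n\le N}\frac{\sigma_n^2}n\longrightarrow0 .
\]
So for large $N$ we have $\Lambda(u_N+\varphi)-\Lambda(u_N)\ge K/4$ with probability at least $p_0/2$.

Suppose that $\Prob(|\Lambda(u_N)-c_N|>A)\le p_0/10$ along a subsequence. The same bound then holds for $u_N+\varphi$, up to $o(1)$. Hence $\Lambda(u_N+\varphi)-\Lambda(u_N)>2A$ has probability at most $p_0/5+o(1)$. Choosing $K>8A$ gives a contradiction.
\end{proof}

We also need to know that $\mu(u_N)$ stays away from $dx$.

\begin{lemma}\label{ball}
Fix $n$ with $a_n>0$. For $0<\eta\le\frac18$ let $\mathcal B_\eta$ be the set of $\mu\in\PP$ with $|\widehat\mu(n)|<\eta$ and $|\widehat\mu(2n)|<\eta$. Then $\Prob(\mu(u_N)\in\mathcal B_\eta)\le(32n\eta/a_n)^2$ for all $N\ge n$.
\end{lemma}

\begin{proof}
Let $\varphi=bz^n+\overline bz^{-n}$ with $b\ne0$, and suppose that $\mu=\mu(u)$ and $\mu(u+\varphi)$ both lie in $\mathcal B_\eta$. We apply \eqref{var} with $\psi=1+\varepsilon bz^n/|b|$ and $\varepsilon=8\eta$. Here
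\[
\int\varphi|\psi|^2d\mu\ge2|b|(\varepsilon-3\eta),\qquad\DD_\mu(\psi)=n\varepsilon^2,\qquad\|\psi\|_\mu^2\le4,
\]
and the last member of \eqref{var} is at most $2|b|\eta$. Therefore $2|b|(\varepsilon-7\eta)\le n\varepsilon^2$, that is, $|b|\le32n\eta$. So when the other Gaussians are fixed, the admissible values of $g_n$ form a set of diameter at most $32n\eta/a_n$. The density of $g_n$ is at most $1/\pi$, and the bound follows.
\end{proof}

\section{Proof of the main results}\label{s:end}
\subsection{Well-posedness and Birkhoff coordinates}
\begin{proof}[Proof of Theorem \ref{main1}]
The bijection is Proposition \ref{ground}. The maps $\Phi$ and $U$ are given by Propositions \ref{pflow} and \ref{pU}, and they are unique because $\Ps$ is dense. The identities in (1) hold on $\Ps$, since \eqref{bo} commutes with translations and conserves $\Lambda$. They extend to $\PP$ by continuity.

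The decomposition in (2) is in Proposition \ref{pU}. The rest of (2) holds because $\PP$ is compact, $\Ps$ is dense and $U$ is continuous. For (3), suppose that $U^{\mu_j}\to U^\mu$. Every limit point $\mu'$ of $\mu_j$ satisfies $U^{\mu'}=U^\mu$, so $\mu'=\mu$ by Proposition \ref{inj}. The converse is the continuity of $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The homeomorphism is Proposition \ref{homeo}. Each $\lambda_n$ is conserved by $\Phi_t$ on $\Ps$, hence on $\PP$, so $\PP_\infty$ is invariant. On $\Ps$, the change of frame \eqref{frame} adds $2n\Lambda=2n\sum_k\gamma_k$ to the frequency $n^2-2\sum_k\min(n,k)\gamma_k$. The sum is $\omega_n$, which proves \eqref{rot} on $\Ps$, and then on $\PP_\infty$ by continuity. The flow is thus a translation on each compact torus $\{|\zeta_n|^2=\gamma_n\text{ for all }n\}$. This gives almost periodicity. The invariance of the product laws follows by conditioning on the moduli.
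\end{proof}

\subsection{Gaussian data}
\begin{proof}[Proof of Theorem \ref{main3}]
Let $\mu_N=\mu(u_N(0))$ and $\xi_N=\Lambda(u_N(0))-c_N$. By \eqref{frame} we have $v_N(t,x)=U^{\mu_N}(t,x-2\xi_Nt)$. Equivalently, for $k\ge1$,
\begin{equation}\label{phase}
A_k(t+i0,\mu_N)=e^{2ik\xi_Nt}\,\widehat{v_N}(t,k),\qquad
\widehat{\Phi_t\mu_N}(k)=e^{2ik\xi_Nt}\,\widehat{\mu(v_N(t))}(k).
\end{equation}

(1) By Proposition \ref{below}, almost surely $\xi_N\to\xi$ and $\mu_N\to\mu$. The measure $\mu$ is absolutely continuous, so it lies in $\PP_\infty$. Both convergence statements now follow from Theorem \ref{main1}. The sets $\mathcal B_\eta$ are open, so Lemma \ref{ball} and Fatou's lemma give $\Prob(\mu=dx)=0$. Since $U^{dx}=0$, Proposition \ref{inj} shows that $U^\mu\ne0$ almost surely.

(2) Suppose that one of the two kinds of convergence holds along a subsequence. Passing to a further subsequence, we may assume that it holds almost surely. By Proposition \ref{above}, after one more extraction there are $\delta>0$ and $K_N\to\infty$ with $\Prob(|\xi_N|\ge K_N)\ge\delta$. By Lemma \ref{ball}, we can choose $\eta$ so that the events
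\[
\{|\xi_N|\ge K_N,\ \mu_N\notin\mathcal B_\eta\}
\]
have probability at least $\delta/2$. With positive probability, infinitely many of them occur. So there is an outcome, and a subsequence, for which the assumed convergence holds, $|\xi_N|\to\infty$, and $\mu_N\to\mu\ne dx$.

Assume first that each $\widehat{v_N}(\cdot,k)$ converges in $L^1(0,T)$. By \eqref{phase} and the Riemann-Lebesgue lemma, $A_k(\cdot+i0,\mu_N)\to0$ in $\mathcal D'(0,T)$. Hence the holomorphic function $A_k(\cdot,\mu)$ has zero boundary values on an interval, and it vanishes identically. Thus $U^\mu=0=U^{dx}$, which contradicts Proposition \ref{inj}.

Assume instead that $\mu(v_N(\cdot))$ converges in $C([0,T];\PP)$. In the same way, $\widehat{\Phi_t\mu_N}(k)\to0$ in $\mathcal D'(0,T)$ for all $k\geq1$. These functions converge uniformly to $\widehat{\Phi_t\mu}(k)$. So $\Phi_t\mu=dx$ on $[0,T]$, and taking $t=0$ gives a contradiction.
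\end{proof}

\end{document}
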